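\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathbb U}
\newcommand{\M}{\mathcal M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\Ad}{Ad}

\title[A Fefferman--Kenig--Pipher theorem in higher rank]{A Fefferman--Kenig--Pipher theorem for harmonic maps into higher rank symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split real semisimple group of rank $r$. A tuple of $r$ measures on the line defines a positive curve in the flag manifold of $G$, and a tuple of $r$ holomorphic differentials on the upper half-plane defines a Higgs bundle in the Hitchin section. We prove that Hitchin's equation gives a bijection between the differentials that satisfy the Carleson measure condition and the tuples of $A_\infty$-weights. No smallness is assumed. The differentials and the flatness of the curve control each other through pointwise estimates. In particular, for every $p>1$, the differentials are $p$-integrable if and only if the logarithms of the weights lie in the $p$-Besov space.
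\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background on boundary regularity and harmonic extensions}
Let $h$ be an increasing homeomorphism of $\R$, and let $\U$ be the upper half-plane. Three theorems relate the measure $dh$ to the complex dilatation of an extension of $h$ to $\U$. By Beurling and Ahlfors \cite{BA}, a quasiconformal extension exists exactly when $dh$ is doubling. By Fefferman, Kenig and Pipher \cite{FKP}, its dilatation can be made to satisfy a Carleson measure condition exactly when $dh$ is an $A_\infty$-weight. This class underlies the BMO Teichm\"uller space of Astala and Zinsmeister \cite{AZ}. Finally, the dilatation can be made $p$-integrable in the hyperbolic metric exactly when $\log h'$ lies in the Besov space $B_p(\R)$. For $p=2$ this is Shen's answer \cite{Sh} to a question of Takhtajan and Teo \cite{TT}. Wei and Matsuzaki \cite{WM} produce the required extension, for all $p>1$ and without a restriction on the norm, by one convolution formula.

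One can also extend $h$ harmonically and use the Hopf differential in place of the dilatation. By Wan \cite{Wa} and Markovi\'c \cite{Ma}, this identifies the universal Teichm\"uller space with the space of bounded quadratic differentials. The square integrable case has recently been studied by Diaf, Markovi\'c and Mesbah \cite{DMM} and by Martin and Yao \cite{MY}.

In higher Teichm\"uller theory, ${\rm SL}_2(\R)$ is replaced by a split group, the Hopf differential by Hitchin's tuple of differentials \cite{Hi}, and $h$ by a positive curve in the flag manifold \cite{La,FG}. Without a cocompact group, the two descriptions have been developed separately. For ${\rm SL}_n(\R)$, Li and Mochizuki \cite{LM} attach a harmonic map to every tuple of bounded differentials. Riestenberg and Smillie \cite{RS} attach one to every quasisymmetric positive curve, and they raise the problem of identifying the two families \cite[\S1.4]{RS}.

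We establish such a correspondence for all split groups on the higher rank analogue of the BMO Teichm\"uller space, and we determine exactly how the regularity of the curve is read from the differentials. Bounded differentials outside the Carleson class are not treated.

\subsection{Parametrization of positive curves}
Let $G$ be a closed connected group of real matrices, stable under transposition, whose Lie algebra is split semisimple of rank $r$. Write $G=N\exp(\fa)K$ for the Iwasawa decomposition and $Y=G/K$ for the symmetric space. Let $\alpha_1,\dots,\alpha_r$ be the simple roots and $e_1,\dots,e_r$ the root vectors fixed in Section 2.

For a tuple $\mu=(\mu_1,\dots,\mu_r)$ of doubling measures on $\R$, define $n=n_\mu:\R\to N$ by
$$
dn=n\sum_i e_i\,d\mu_i,\qquad n(0)=1.
$$
The solution is a finite sum of iterated integrals. The \emph{positive curve} of $\mu$ is $x\mapsto n(x)o^-$, where $o^-$ is the flag opposite to the flag $o$ fixed by $N$. For ${\rm SL}_3(\R)$ it is a convex plane curve with its tangent lines; one measure records the abscissa and the other the slope. For $z=x+iy\in\U$ put $I(z)=[x-y,x+y]$ and
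$$
F_\mu(z)=n(x)\exp(a_\mu(z))K\in Y,\qquad \alpha_i(a_\mu(z))=\log\mu_i(I(z)).
$$
Multiplying the $\mu_i$ by positive constants replaces $F_\mu$ by a $G$-translate. Let $\mathcal W$ be the set of tuples of $A_\infty$-weights modulo such constants. The $A_\infty$-constant of a weight $w$ is
$$
[w]=\sup_I\Big(\frac1{|I|}\int_Iw\Big)\exp\Big(-\frac1{|I|}\int_I\log w\Big).
$$

For a function $b\ge0$ on $\U$ put
$$
\|b\|_C^2=\sup_I\frac1{|I|}\int_I\int_0^{|I|}b^2\,\frac{dy\,dx}y .
$$
Let $m_1,\dots,m_r$ be the exponents of $G$. We regard a tuple $q=(q_1,\dots,q_r)$ of holomorphic functions on $\U$ as differentials of degrees $m_j+1$, with pointwise norm $|q|=\sum_jy^{m_j+1}|q_j|$. Let $\mathcal Q$ be the space of tuples with $\|q\|_C:=\||q|\|_C<\infty$. We show in Section 4 that, for $q\in\mathcal Q$, Hitchin's equation has a unique solution at bounded distance from the Fuchsian metric. It determines a harmonic map $f_q:\U\to Y$ up to translation by $G$. For ${\rm SL}_n(\R)$ this is the solution of \cite{LM}.

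\begin{theorem}\label{main}
For every $q\in\mathcal Q$ there is a unique $\mu\in\mathcal W$ such that a translate of $f_q$ is at bounded distance from $F_\mu$. It is the only harmonic map at bounded distance from $F_\mu$. The map $q\mapsto\mu$ is a bijection from $\mathcal Q$ onto $\mathcal W$, and
$$
\|q\|_C^2\asymp\sum_i\log[\mu_i],
$$
with constants that depend only on $G$ and on an upper bound for either side.
\end{theorem}

The comparison of norms comes from a pointwise one. For a measure $\nu$ and an interval $I=[s,s']$, define the flatness number
$$
\delta_\nu(I)=\sup_{t\in I}\left|\frac{\nu([s,t])}{\nu(I)}-\frac{t-s}{|I|}\right|,
$$
a version of the $\beta$-number of Jones \cite{Jo}. Put $\delta_\nu(z)=\delta_\nu(I(z))$ and $\delta_\mu=\max_i\delta_{\mu_i}$. Let $d$ and $dA$ denote hyperbolic distance and area.

\begin{theorem}\label{pointwise}
Let $q$ and $\mu$ correspond as above, and let $p>1$. There are $\sigma>1$ and $C$, depending only on $G$, $p$ and an upper bound for $\|q\|_C$, such that for all $z\in\U$,
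\begin{align*}
|q|(z)^p&\le C\int_\U e^{-\sigma d(z,\zeta)}\delta_\mu(\zeta)^p\,dA(\zeta),\\
\delta_\mu(z)^p&\le C\int_\U e^{-\sigma d(z,\zeta)}|q|(\zeta)^p\,dA(\zeta).
\end{align*}
\end{theorem}

\subsection{Applications to the Weil--Petersson and BMO classes}
Recall that $u\in B_p(\R)$ if $\iint|u(s)-u(t)|^p|s-t|^{-2}\,ds\,dt<\infty$. The Besov parametrization of the $p$-Weil--Petersson Teichm\"uller space extends to every rank.

\begin{corollary}\label{wp}
For $1<p<\infty$, the correspondence restricts to a bijection between the tuples $q$ with $|q|\in L^p(dA)$ and the tuples $(e^{u_1},\dots,e^{u_r})$, where the $u_i\in B_p(\R)$ are real-valued and are taken modulo constants.
\end{corollary}

The case of rank one reads as follows.

\begin{corollary}\label{rankone}
Let $h$ be a quasisymmetric homeomorphism of $\R$, and let $q\,dz^2$ be the Hopf differential of its quasiconformal harmonic extension. Then $dh$ is an $A_\infty$-weight if and only if $y^3|q(z)|^2\,dx\,dy$ is a Carleson measure.
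\end{corollary}

\subsection{Plan of this paper}
Section 2 contains preliminaries. In Section 3 we extend a positive curve to $\U$ by a convolution formula, in the spirit of \cite{BA,FKP,WM}.

In Section 4 we solve the harmonic map equation and Hitchin's equation by one argument. It rests on the convexity used by Corlette, Donaldson and Simpson \cite{Co,Do,Si}. The idea that coercivity is needed only on average is due to \cite{RS}. Here the Green potential of a Carleson measure supplies a barrier.

In Section 5 we recover the curve from the harmonic map. The main point is an a priori bound for its doubling constants in terms of the Carleson norm. Section 6 concludes by a continuity argument, whose openness part is a non-equivariant form of the structural stability used in \cite{La}.

\section{Preliminaries on Carleson measures, weights, and split groups}

\subsection{Carleson measures}
We write $D(z,R)$ for hyperbolic discs and $k_\sigma*b=\int e^{-\sigma d(\cdot,\zeta)}b(\zeta)\,dA(\zeta)$. We write $b\prec b'$ if for every $p>1$ there are $\sigma>1$ and $C$ with $b^p\le C\,k_\sigma*(b')^p$. Thus Theorem \ref{pointwise} says that $|q|\prec\delta_\mu\prec|q|$.

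\begin{lemma}\label{prec}
The relation $\prec$ is transitive. If $b\prec b'$, then $\sup b+\|b\|_C\lesssim\|b'\|_C$, and $\|b\|_{L^p(dA)}\lesssim\|b'\|_{L^p(dA)}$ for $1<p<\infty$.
\end{lemma}

\begin{proof}
The kernel $e^{-\sigma d}$ is integrable for $\sigma>1$. Integration in Fermi coordinates about the geodesic through two points gives $k_\sigma*k_\tau\lesssim k_\tau$ for $\sigma>\tau\ge1$. Also $\|b\|_C^2\asymp\sup k_1*b^2$ by \cite[Lemma VI.3.3]{Ga}. These three facts give the assertions.
\end{proof}

Call $b$ \emph{regular} if $b(z)\lesssim\int_{D(z,R)}b\,dA$ for some fixed $R$. In that case the supremum of $b$ over discs of any fixed radius is $\prec b$. Moreover, for $s>0$,
\begin{equation}\label{supconv}
b_s(z):=\sup_\zeta e^{-sd(z,\zeta)}b(\zeta)\quad\text{satisfies}\quad b_s^p\lesssim k_{sp}*b^p .
\end{equation}
The function $|q|$ is regular by the mean value inequality. If $\nu$ is doubling, then $\delta_\nu(I)\lesssim\delta_\nu(I')$ for intervals $I\subset I'$ of comparable length, so $\delta_\nu$ is regular too.

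\subsection{Weights}
We use the standard properties of $A_\infty$-weights: they are doubling, satisfy a reverse H\"older inequality, and have logarithms in BMO, with constants controlled by $[w]$; see \cite{Hr} and \cite[VI.6]{Ga}. The next lemma is a form of results in \cite{FKP,Bu}.

\begin{lemma}\label{fkp}
A doubling measure $\nu$ is an $A_\infty$-weight if and only if $\|\delta_\nu\|_C<\infty$. In that case $\|\delta_\nu\|_C^2\asymp\log[\nu]$, with constants depending on the doubling constant.
\end{lemma}

\begin{proof}
Let $J_\pm$ be the halves of an interval $J$, and put $\tau(J)=|\nu(J_+)-\nu(J_-)|/\nu(J)$. By doubling, $\tau\le1-c$. Let $w$ be the density of the absolutely continuous part of $\nu$, and let $\mathcal D(I)$ be the family of dyadic subintervals of $I$. Then
\begin{equation}\label{entropy}
-\frac12\sum_{J\in\mathcal D(I)}|J|\log(1-\tau(J)^2)=|I|\log\frac{\nu(I)}{|I|}-\int_I\log w.
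\end{equation}
Indeed, the partial sums telescope, with the dyadic martingale $w_k$ of $\nu$ in place of $w$. Jensen's inequality gives $\int\log w_k\ge\int\log w$. Fatou's lemma gives the reverse inequality in the limit, since the $\log^+w_k$ are uniformly integrable.

If the right side of \eqref{entropy} is $O(|I|)$ for all $I$, then $\nu(I)\lesssim\int_Iw$, so $\nu=w\,dx$ and $[w]<\infty$. It remains to compare $\|\delta_\nu\|_C^2$ with $\sup_I|I|^{-1}\sum_{\mathcal D(I)}|J|\tau(J)^2$.

One inequality follows from $\tau(J)\le2\delta_\nu(J)$ and the regularity of $\delta_\nu$. For the other, iterate $\delta_\nu(I)\le\tau(I)+\frac12\max\delta_\nu(I_\pm)$ and apply the Cauchy--Schwarz inequality to get
$$
\delta_\nu(I)^2\lesssim\sum_{J\in\mathcal D(I)}(|J|/|I|)^{3/2}\tau(J)^2 .
$$
Hence $\sum_{\mathcal D(I)}|J|\delta_\nu(J)^2\lesssim\sum_{\mathcal D(I)}|J|\tau(J)^2$. Finally, each $I(z)$ with $z$ in a given Carleson box lies in an interval of comparable length from one of two dyadic trees shifted by one third.
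\end{proof}

Fix a smooth even function $\varphi\ge0$ with support $[-1,1]$ and integral $1$, and put $\varphi_y(t)=y^{-1}\varphi(t/y)$.

\begin{lemma}\label{besov}
A real-valued function $u$ belongs to $B_p(\R)$ if and only if $e^u$ is an $A_\infty$-weight and $\delta_{e^u}\in L^p(dA)$.
\end{lemma}

\begin{proof}
Let $u\in B_p(\R)$. By \cite[Proposition 2.3, Lemma 2.6]{WM}, $e^u\in A_\infty$, and for each $k$ the averages of $e^{k|u-u_I|}$ over intervals $I$ are bounded. As in \cite{WM}, H\"older's inequality gives
$$
\delta_{e^u}(I)^p\lesssim\Big(\frac1{|I|}\int_I|u-u_I|e^{|u-u_I|}\Big)^p\lesssim\frac1{|I|^2}\int_I\!\int_I|u(s)-u(t)|^p\,ds\,dt .
$$
Take $I=I(z)$ and integrate with respect to $dA$.

Conversely, $W=\log(e^u*\varphi_y)$ tends to $u$ almost everywhere as $y\to0$, and integration by parts gives $y|\nabla W|\lesssim\delta_{e^u}$. Estimate $u(x+t)-u(x)$ by integrating $|\nabla W|$ along three sides of the square over $[x,x+t]$. Hardy's inequality then gives $u\in B_p(\R)$.
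\end{proof}

\subsection{Split groups}
Write $\fg=\fk\oplus\fp$ for the decomposition into antisymmetric and symmetric matrices, with the Hilbert--Schmidt norm. Define $\rho\in\fa$ by $\alpha_i(\rho)=1$, and normalize the $e_i$ so that $e=\sum e_i$ satisfies $[e,e^T]=2\rho$. Write $e=\kappa+\lambda$ with $\kappa\in\fk$ and $\lambda\in\fp$. Then $\rho$ and $\lambda$ generate a principal $\mathfrak{sl}_2$, whose centralizer in $\fg^\C$ is zero.

The group $S=N\exp\fa$ acts simply transitively on $Y$. The centralizer $Z$ of $\fa$ in $K$ is finite and acts on each root space by a sign. Put $B=ZS$. The flag manifold $G/B=K/Z$ has a $K$-invariant metric and contains the flags $o$ and $o^-$ fixed by $B$ and $B^-=B^T$. As all $\alpha_i(H)\to+\infty$, we have $\exp(H)\zeta\to o$, uniformly on compact sets of flags $\zeta$ transverse to $o^-$. The same holds with $o$ and $o^-$ exchanged as all $\alpha_i(H)\to-\infty$. For $n\in N$ let $n_i$ be the coefficient of $e_i$ in $\log n$. The map $n\mapsto n_i$ is a homomorphism.

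\begin{lemma}\label{transverse}
Every flag $\zeta$ is transverse to $\exp(xe)o^-$ for all but finitely many $x\in\R$.
\end{lemma}

\begin{proof}
The condition is algebraic in $x$. If it failed identically, an arc of the curve would lie in one non-open orbit of the stabilizer of $\zeta$. Translate by some $\exp(xe)$ so that the arc passes through $o^-$. Write $\zeta=bwo$ with $b\in B^-$ and $w$ in the Weyl group. Tangency to the orbit means that $\Ad(b^{-1})e\in\Ad(w)\fb+\fb^-$. Modulo $\fb^-$, this vector is $\sum c_ie_i$ with all $c_i\neq0$. So $w^{-1}$ maps each simple root to a positive root. Hence $w=1$, and the orbit is open after all.
\end{proof}

Put $E=(\lambda-i\rho)/2$. It is a principal nilpotent element of $\fp^\C$, and $[\kappa,E]=iE$. We use the following results of Kostant and Rallis \cite{Ko,KR}; see also \cite{Hi}.
\begin{itemize}
\item The centralizer of $\bar E$ lies in $\fp^\C$ and has a basis $X_1,\dots,X_r$ with $[\kappa,X_j]=-im_jX_j$.
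\item There are invariant polynomials $p_j$, homogeneous of degree $m_j+1$, with $p_j(E+\sum t_kX_k)=t_j$.
\item Every element of the slice $\Sigma=E+\sum\C X_j$ has zero centralizer in $\fk^\C$.
\end{itemize}
Since $\dim\fp=\dim\fk+r$, it follows that the map
\begin{equation}\label{slice}
K^\C\times\Sigma\to\fp^\C,\qquad(h,X)\mapsto\Ad(h^{-1})X,
\end{equation}
is everywhere a local biholomorphism.

\section{A Beurling--Ahlfors extension for positive curves}

We write a smooth $\fg$-valued one-form on $\U$ as
$$
\theta=\theta_1\frac{dx}y+\theta_2\frac{dy}y=A+\Psi,
$$
where $A$ is $\fk$-valued and $\Psi$ is $\fp$-valued. A \emph{framing} of a map $f:\U\to Y$ is a smooth map $g:\U\to G$ with $f=gK$. Its form is $g^{-1}dg$. The framing is \emph{triangular} if it takes values in $S$. The Fuchsian framing $g_0=\exp(xe)y^\rho$ has the form $\theta^0=A^0+\Psi^0$ with $\theta^0_1=e$ and $\theta^0_2=\rho$.

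H\"older norms on $D(z,1)$ are computed after moving $z$ to $i$ by an affine map. Let $C_b^{k,1/2}$ be the space of functions for which these norms are bounded in $z$. Put
$$
\beta_\theta(z)=\|(\theta_1-e,\theta_2-\rho)\|_{C^{1,1/2}(D(z,1))}.
$$
This function is regular. We call $\theta$, or a framing with form $\theta$, \emph{admissible} if $\|\beta_\theta\|_C<\infty$. Then $\beta_\theta$ is bounded.

\begin{proposition}\label{extension}
For every tuple $\mu$ of doubling measures there is a triangular framing $g_\mu$, with form $\theta_\mu$, such that $g_\mu K$ is at bounded distance from $F_\mu$ and $\beta_{\theta_\mu}\prec\delta_\mu$. The constants depend only on $G$ and the doubling constants. For Lebesgue measures, $g_\mu=g_0$.

If $\mu=(w_i)\in\mathcal W$ and $\mu^t=(w_i^t)$ for $0\le t\le1$, then $\theta_{\mu^t}$ is continuous in $t$ in $C_b^{1,1/2}$, and $\|\beta_{\theta_{\mu^t}}\|_C$ is bounded in terms of the $[w_i]$.
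\end{proposition}

\begin{proof}
Define $g_\mu=m\exp a$, where $a(z)\in\fa$ and $m(z)\in N$ are given by
$$
\alpha_i(a(z))=\log\big(y\,\mu_i*\varphi_y(x)\big),\qquad\int\varphi_y(x-t)\log\big(m(z)^{-1}n(t)\big)\,dt=0 .
$$
The second condition defines a centre of mass in $N$, as in \cite{BK}. By the Campbell--Hausdorff formula it can be solved uniquely, by induction on the height of the roots. The solution $\log m(z)$ is a polynomial in finitely many convolutions $P(n)*\varphi_y(x)$, where $P$ is a polynomial on $N$. Since $\varphi$ is even, Lebesgue measures give $g_0$.

The construction commutes with affine changes of variable. Multiplying the $\mu_i$ by constants, or translating $n$ on the left, only translates $g_\mu$ on the left. So it is enough to work on $D(i,1)$, with $\mu_i(I)=|I|$ for $I=[-4,4]$.

For two such tuples $\mu,\mu'$, integration by parts in the identity $d(nn'^{-1})=n\sum e_i\,d(\mu_i-\mu_i')\,n'^{-1}$ gives
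\begin{equation}\label{chen}
\sup_I|n-n'|\lesssim\max_i\sup_I|n_i-n_i'|.
\end{equation}
By doubling, $\mu_i*\varphi_y\asymp1$ on $D(i,1)$. Hence $g_\mu$ is bounded there, and it and its derivatives are Lipschitz functions of $(n_i|_I)$ in the supremum norm. This gives the distance bound. Comparison with Lebesgue measure gives $\beta_{\theta_\mu}(x+iy)\lesssim\delta_\mu(x+4iy)$.

Finally let $w=e^u\in A_\infty$. Jensen's inequality gives $[w^t]\le[w]$, so Lemma \ref{fkp} bounds the Carleson norms. On any interval $I$, the $t$-derivative of the probability density $w^t/\int_Iw^t$ has $L^1$ norm at most
$$
\frac2{|I|}\int_I|u-u_I|(1+e^{u-u_I}).
$$
This is bounded uniformly in $I$, by the reverse H\"older and John--Nirenberg inequalities. Continuity in $t$ follows.
\end{proof}

\section{Harmonic maps and Hitchin's equation}

\subsection{Two equations}
Let $\nabla=d+[A,\cdot]$, and write $\Psi=\Phi+\bar\Phi$ with $\Phi$ of type $(1,0)$. We consider two right actions on forms, each with an associated operator $\M$.
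\begin{itemize}
\item[(I)] A map $h:\U\to G$ acts by $\theta\cdot h=h^{-1}\theta h+h^{-1}dh$. We put $\mathfrak m=\fp$ and $\M(\theta)=\nabla^*\Psi$.
\item[(II)] A map $h:\U\to K^\C$ acts by $A^{0,1}\mapsto h^{-1}A^{0,1}h+h^{-1}\bar\partial h$ and $\Phi\mapsto h^{-1}\Phi h$. The other components are determined by reality. We put $\mathfrak m=i\fk$ and $\M(\theta)=-i*(dA+A\wedge A+\Psi\wedge\Psi)$.
\end{itemize}
In both cases $h$ factors uniquely as $e^sk$ with $s\in\mathfrak m$ and $k\in K$. The operator $\M$ is equivariant under $K$-valued maps, and $\M(\theta^0)=0$.

If $\theta$ is the form of a framing of $f$, the equation $\M=0$ in case (I) says that $f$ is harmonic, or equivalently that $\bar\partial_A\Phi=0$. Conversely, suppose that $\bar\partial_A\Phi=0$, a condition preserved by action (II). Then $\M=0$ in case (II) is Hitchin's equation. It says that $\theta$ is flat, hence is the form of a framing of a harmonic map.

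Along the path $\theta\cdot e^{ts}$ we have
$$
\text{(I)}\quad\dot A=[\Psi,s],\quad\dot\Psi=\nabla s;\qquad\text{(II)}\quad\dot A=-i*\nabla s,\quad\dot\Psi=[i*\Psi,s].
$$
In both cases, therefore, the derivative of $\M$ is
$$
Js=\nabla^*\nabla s+\sum_{j=1}^2[\Psi_j,[\Psi_j,s]].
$$
Let $V_\theta(z)$ be the minimum of $\sum_j|[\Psi_j,s]|^2$ over unit vectors $s\in\mathfrak m$. Since $\rho$ and $\lambda$ have no common centralizer, forms with bounded $\beta_\theta$ satisfy
\begin{equation}\label{V}
V_\theta\ge\max(0,c-C\beta_\theta),\qquad|\M(\theta)|\le C\beta_\theta .
\end{equation}
Below, $\Delta$ is the hyperbolic Laplacian.

\begin{lemma}\label{convexity}
Let $s$ be of class $C^2$ with $\M(\theta\cdot e^s)=0$. Where $s\ne0$,
\begin{equation}\label{basic}
\Delta|s|\ge cV_\theta\frac{|s|}{1+|s|}-|\M(\theta)|.
\end{equation}
Moreover $\Delta|s|^2\ge c'|ds|^2-C'$, where $c'>0$ and $C'$ depend on bounds for $|s|$ and $\beta_\theta$.
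\end{lemma}

\begin{proof}
Use the subscript $t$ for $\theta\cdot e^{ts}$, and put $\phi_t=[\Psi_t,s]$ and $\psi_t=\nabla_ts$. Pointwise, $\langle J_ts,s\rangle=-\frac12\Delta|s|^2+|\psi_t|^2+|\phi_t|^2$. Integration in $t$ gives
$$
\tfrac12\Delta|s|^2=\langle\M(\theta),s\rangle+\int_0^1(|\psi_t|^2+|\phi_t|^2)\,dt.
$$
If $\psi_t^\perp$ is the component orthogonal to $s$, then $|\psi_t|^2=|d|s||^2+|\psi_t^\perp|^2$. In both cases $|\dot\phi_t|\le C|s|(|\psi_t^\perp|+|\phi_t|)$. Hence
$$
V_\theta|s|^2\le|\phi_0|^2\le\int_0^1(|\phi_t|^2+2|\phi_t||\dot\phi_t|)\,dt\le C(1+|s|)\int_0^1(|\psi_t^\perp|^2+|\phi_t|^2)\,dt.
$$
This proves \eqref{basic}. For bounded $s$ we have $|\dot\psi_t|\lesssim|\psi_t|+|\phi_t|$, and the same argument bounds $|\psi_0|^2$. This gives the second inequality.
\end{proof}

We use the following maximum principle. If a continuous function $\psi$ on $\U$ is bounded above, and $\Delta\psi$ is at least a positive constant wherever $\psi>0$, then $\psi\le0$. To see this, maximize $\psi-\varepsilon\log\cosh d(\cdot,i)$.

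Let $\Gamma_c$ be the Green kernel of $-\Delta+c$, for $c\ge0$. It has a logarithmic singularity and decays like $e^{-\sigma d}$, where $\sigma\ge1$ and $\sigma(\sigma-1)=c$. For admissible $\theta$, choose a smooth regular function $b$ with $\beta_\theta\le b\prec\beta_\theta$. Then $\Gamma_0*b^2$ is bounded by the Carleson condition. Given constants $c,C>0$, a large $C'$ therefore makes $v=1+C'\,\Gamma_0*b^2$ satisfy
\begin{equation}\label{barrier}
1\le v\lesssim1,\qquad\Delta v=-C'b^2\le c/4-Cb .
\end{equation}

\begin{lemma}\label{linear}
Let $\theta$ be admissible, $c_0>0$, and $L\ge0$. If $\phi\ge0$ is bounded and continuous, and $\Delta\phi\ge c_0V_\theta\phi-L$ wherever $\phi>0$, then $\sup\phi\lesssim L$.
\end{lemma}

\begin{proof}
By \eqref{V} and \eqref{barrier}, we can choose $v$ with $\Delta v\le c_0V_\theta-c_1\le c_0V_\theta v-c_1$ for some $c_1>0$. Apply the maximum principle to $\phi-(L/c_1+\varepsilon)v$.
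\end{proof}

\begin{proposition}\label{solve}
Let $\theta$ be admissible. In each of the cases {\rm(I)} and {\rm(II)}, there is a unique bounded $C^2$ map $s:\U\to\mathfrak m$ with $\M(\theta\cdot e^s)=0$. It is smooth, and
$$
\|s\|_{C_b^{2,1/2}}\lesssim1,\qquad\beta_{\theta\cdot e^s}\prec\beta_\theta,
$$
with constants depending only on $G$ and an upper bound for $\|\beta_\theta\|_C$. The solution $s\in C_b^{2,1/2}$ depends continuously on the admissible form $\theta\in C_b^{1,1/2}$.
\end{proposition}

\begin{proof}
We first estimate a solution $s\in C_b^{2,1/2}$. By \eqref{V} and \eqref{basic},
$$
\Delta|s|\ge c|s|/(1+|s|)-Cb.
$$
With $v$ as in \eqref{barrier}, this gives $\Delta(|s|-v)\ge c/4$ wherever $|s|>v$. So $|s|\le v\lesssim1$. It follows that $\Delta|s|\ge c'|s|-Cb$. The maximum principle, applied to $|s|-C\,\Gamma_{c'}*b-\varepsilon$, yields $|s|\le C\,\Gamma_{c'}*b$. By Jensen's inequality, $|s|\prec\beta_\theta$.

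The second order term of the equation is $(\sinh({\rm ad}\,s)/{\rm ad}\,s)\Delta s$, so $|\Delta s|\lesssim1+|ds|^2$. We claim that $|ds|\lesssim1$. Otherwise, take a sequence of solutions with $\sup|ds|\to\infty$, and rescale at points where $|ds|$ is almost maximal. Elliptic estimates give a $C^1_{\rm loc}$ limit on $\C$ which is bounded and nonconstant. By Lemma \ref{convexity} it satisfies $\Delta|s|^2\ge c'|ds|^2$ weakly for the Euclidean metric. This is impossible, since bounded subharmonic functions on $\C$ are constant.

Schauder estimates now bound $s$ in $C_b^{2,1/2}$. We may then regard the equation as a linear equation for $s$, with coefficients bounded in $C_b^{0,1/2}$ and source $\M(\theta)$. Therefore
$$
\|s\|_{C^{2,1/2}(D(z,1))}\lesssim\sup_{D(z,2)}(|s|+\beta_\theta).
$$
This proves $\beta_{\theta\cdot e^s}\prec\beta_\theta$. In particular $\theta'=\theta\cdot e^s$ is admissible.

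The operator $J$ of $\theta'$ satisfies $\Delta|u|\ge V_{\theta'}|u|-|Ju|$ wherever $u\ne0$. By Lemma \ref{linear} and Schauder estimates, the operators $J+t:C_b^{2,1/2}\to C_b^{0,1/2}$ are uniformly bounded below for $0\le t\le1$. For $t=1$ the operator is onto, as one sees by solving Dirichlet problems on an exhaustion. Hence $J$ is invertible. At a solution, the derivative of $s\mapsto\M(\theta\cdot e^s)$ is $J$ composed with a pointwise linear isomorphism, so the implicit function theorem applies.

It follows that the set of $t\in[0,1]$ for which $\theta^0+t(\theta-\theta^0)$ has a solution in $C_b^{2,1/2}$ is open. It is closed by the estimates above, and it contains $0$. This proves existence.

Any other bounded solution gives a bounded $s'$ with $\M(\theta'\cdot e^{s'})=0$. Since $\M(\theta')=0$, inequality \eqref{basic} and Lemma \ref{linear} with $L=0$ give $s'=0$. Continuity follows from uniqueness and the implicit function theorem.
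\end{proof}

\subsection{The two families of harmonic maps}
For $q\in\mathcal Q$, put
$$
\Phi^q=\Big(E+\sum_jy^{m_j+1}q_jX_j\Big)\frac{dz}y,\qquad\theta^q=A^0+\Phi^q+\overline{\Phi^q}.
$$
This is the Hitchin section, written in a unitary frame for the Fuchsian metric. We have $A^0=\kappa\,dx/y$, and the relations $[\kappa,E]=iE$ and $[\kappa,X_j]=-im_jX_j$ give $\bar\partial_{A^0}\Phi^q=0$. Also $p_j(\Phi^q)=q_j\,dz^{m_j+1}$, and Cauchy's estimates give $\beta_{\theta^q}\prec|q|$.

Proposition \ref{solve} in case (II) now provides a flat form $\theta^q\cdot e^s$. It is the form of an admissible framing of a harmonic map, which we call $f_q$. It satisfies
\begin{equation}\label{fq}
\beta_{\theta^q\cdot e^s}\prec|q|.
\end{equation}

For $\mu\in\mathcal W$, the form $\theta_\mu$ is admissible. Proposition \ref{solve} in case (I) shows that exactly one harmonic map $f^\mu=g_\mu e^sK$ lies at bounded distance from $F_\mu$. Let $\Phi$ be the Higgs field of this framing, and define holomorphic differentials $q(\mu)$ by $p_j(\Phi)=q_j(\mu)\,dz^{m_j+1}$. Since $p_j(E)=0$,
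\begin{equation}\label{qmu}
|q(\mu)|\lesssim\beta_{\theta_\mu\cdot e^s}\prec\delta_\mu .
\end{equation}
In particular $q(\mu)\in\mathcal Q$.

\begin{proposition}\label{hitchin}
For $\mu\in\mathcal W$, the map $f^\mu$ is a translate of $f_{q(\mu)}$.
\end{proposition}

\begin{proof}
Let $\vartheta_t$ be the form of the above framing of $f^{\mu^t}$, and put $q^t=q(\mu^t)$. By Propositions \ref{extension} and \ref{solve}, $\vartheta_t$ is continuous in $t$ in the supremum norm, and $\|q^t\|_C$ is bounded.

Let $T$ be the set of $t\in[0,1]$ for which $\vartheta_t=\theta^{q^t}\cdot h_t$ under action (II), with a smooth bounded map $h_t:\U\to K^\C$. Then $0\in T$. For $t\in T$ write $h_t=e^{s_t}k_t$. Since $\vartheta_t$ is flat, $s_t$ is the solution in Proposition \ref{solve}. Thus $f^{\mu^t}$ is a translate of $f_{q^t}$, and it suffices to show that $T=[0,1]$.

The maps $s_t$ are uniformly bounded in $C_b^{2,1/2}$. The maps $k_t$ have uniformly bounded derivatives, because they are gauge transformations between uniformly bounded forms. Passing to locally uniform limits shows that $T$ is closed.

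Let $t_0\in T$. The pairs $(h_{t_0}(z),\,y\Phi^{q^{t_0}}(z)/dz)$ lie in a compact subset of $K^\C\times\Sigma$. Apply the inverse function theorem to \eqref{slice}, uniformly on this set. For $t$ near $t_0$, we obtain a smooth bounded $h_t$ that conjugates the Higgs field of $\vartheta_t$ into the slice. The invariants $p_j$ show that the conjugated field is $\Phi^{q^t}$.

So $\vartheta_t$ and $\theta^{q^t}\cdot h_t$ have the same Higgs field, and it is holomorphic for both connections. The difference of their $(0,1)$-parts takes values in $\fk^\C$ and commutes with this field, so it vanishes. Hence $T$ is open.
\end{proof}

\section{Boundary values of admissible framings}

Let $g$ be an admissible framing of a map $f$, with form $\theta$, and put $\beta=\beta_\theta$. Unless stated otherwise, constants in this section depend only on $G$ and an upper bound for $\|\beta\|_C$.

Let $\hat g=m\exp a=gk$ be the triangular framing of $f$, where $m$, $a$, $k$ take values in $N$, $\fa$, $K$. Its form $\hat\theta$ takes values in $\fa\oplus\fn$, so it is determined by its $\fp$-part $\Ad(k^{-1})\Psi$. It follows that $\hat\theta$ is bounded and Lipschitz. Its $\fa$-component is $da$, and its $e_i$-component is $e^{-\alpha_i(a)}dm_i$.

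The flag $g^{-1}o=ko$ measures the difference between the two framings. Put $\chi=\min(|\ell|,1)$ if $g^{-1}o=\exp(\ell)o$ with $\ell\in\fn^-=\fn^T$, and put $\chi=1$ otherwise. This is comparable to the distance from $k$ to $Z$. Hence the Lipschitz function
$$
\gamma={\rm dist}\big(\hat\theta,\Ad(Z)\theta^0\big)\quad\text{satisfies}\quad\gamma\lesssim\chi+\beta .
$$
For an interval $I$, let $T(I,R)$ be the set of points with $x\in I$ and $e^{-R}|I|<y<|I|$. Means over $T(I,R)$ are taken with respect to $dx\,dy/y$.

\begin{lemma}\label{mean}
For every $\varepsilon>0$ there are arbitrarily large $R$, depending only on $\varepsilon$ and the data above, such that the mean of $\gamma$ over every $T(I,R)$ is less than $\varepsilon$.
\end{lemma}

\begin{proof}
The mean of $\beta$ is $O(R^{-1/2})$, so it suffices to treat $\chi$.

For any flag $\zeta$, Lemma \ref{transverse} shows that $g_0(z)^{-1}\zeta=y^{-\rho}\exp(-xe)\zeta$ tends to $o$ as $y\to0$, for all but finitely many $x$. The convergence is locally uniform on the set of transverse pairs. By compactness of $G/B$, there is $R_0\in(\log2)\mathbb N$ such that the mean distance from $g_0^{-1}\zeta$ to $o$ over $T([0,1],R_0)$ is as small as we wish, for all $\zeta$ at once.

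By continuous dependence for ordinary differential equations, there is $\varepsilon_1>0$ such that the mean of $\chi$ is small over each $T(J,R_0)$ on which $\beta\le\varepsilon_1$. Divide $T(I,lR_0)$ into boxes of this kind. By the Carleson condition and the regularity of $\beta$, those on which $\sup\beta>\varepsilon_1$ have total measure at most $C(R_0,\varepsilon_1)|I|$. The whole box has measure $lR_0|I|$, so the lemma follows for large $l$.
\end{proof}

Suppose now that $f$ is at bounded distance from $F_\mu$, where $\mu$ is a tuple of doubling measures. Then $a-a_\mu$ is bounded, and
\begin{equation}\label{model}
\hat g(z)=n(x)\exp(a(z))\,b(z)\quad\text{with $b(z)\in N$ bounded.}
\end{equation}
By the reverse doubling inequality, every positive root $\alpha$ satisfies
\begin{equation}\label{contraction}
\alpha\big(a(x,y')-a(x,y)\big)\ge c\log(y'/y)-C\qquad(y'>y).
\end{equation}
In particular $m(x,y)\to n(x)$ as $y\to0$. So far, these constants depend on $\mu$ and on the distance. The next proposition removes that dependence.

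\begin{proposition}\label{apriori}
The doubling constants of $\mu$ and the distance $\sup d_Y(f,F_\mu)$ are bounded in terms of $G$ and $\|\beta\|_C$ alone.
\end{proposition}

\begin{proof}
\emph{Step 1: good vertical rays.} Fix a small $\varepsilon>0$ depending on $G$, and take a large $R$ from Lemma \ref{mean}. Given an interval $I$, choose $x_1\in I$ such that the integral of $\gamma\,dy/y$ over the vertical segment of $T(I,R)$ above $x_1$ is at most $\varepsilon R$. Choose a closed interval $I_1\subset I$ of length $e^{-R}|I|$ containing $x_1$. Since $\gamma$ is Lipschitz, the corresponding integral is at most $\varepsilon R+C\le2\varepsilon R$ at every point of $I_1$.

Repeat this with $I_1$, and so on. The nested intervals shrink to a point $x'\in I$ with
$$
\int_t^{|I|}\gamma(x',y)\frac{dy}y\le2\varepsilon\log\frac{|I|}t+C\qquad(0<t<|I|).
$$
Put $z'=(x',|I|)$. Since $y\partial_ya=\rho+O(\gamma)$, every positive root satisfies
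$$
\alpha(a(x',t)-a(z'))\le\tfrac12\log(t/|I|)+C.
$$
The path $\tilde m(t)=\hat g(z')^{-1}m(x',t)\exp a(z')$ in $N$ equals $1$ at $t=|I|$, and
\begin{equation}\label{ray}
\tilde m^{-1}t\partial_t\tilde m=\Ad\big(\exp(a(x',t)-a(z'))\big)\hat\theta_2^{\,\fn},
\end{equation}
where the superscript denotes the $\fn$-component. The right side is $O((t/|I|)^{1/2})$. So the limit $\hat g(z')^{-1}n(x')\exp a(z')$ is bounded.

\emph{Step 2: the upper bound.} Given $z=x+iy$, apply Step 1 to $[x-2y,x-y]$ and to $[x+y,x+2y]$. We get points $x_-$ and $x_+$ on either side of $I(z)$ for which $\hat g(z)^{-1}n(x_\pm)\exp a(z)$ is bounded. Taking $e_i$-coordinates, and using that $\mu_i$ is positive, we obtain
$$
\mu_i(I(z))\le\mu_i([x_-,x_+])\lesssim e^{\alpha_i(a(z))}.
$$
The iterated integrals that make up $n(x_-)^{-1}n(x)$ are bounded by products of these masses. Hence $\hat g(z)^{-1}n(x)\exp a(z)$ is bounded too. In particular,
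\begin{equation}\label{err}
|m_i(z)-n_i(x)|\le C_1e^{\alpha_i(a(z))}\qquad\text{for all }z.
\end{equation}

\emph{Step 3: the lower bound.} Put $L=20C_1+20$. Apply Lemma \ref{mean} with a much smaller $\varepsilon$, and use again that $\gamma$ is Lipschitz. We find a horizontal segment $[z_1,z_2]$ above $I(z)$, of hyperbolic length $L$ and at bounded distance from $z$, on which $\gamma$ is as small as we wish in terms of $L$.

On this segment, $e^{\alpha_i(a)}$ is nearly constant, and $y\partial_xm_i$ is nearly $\pm e^{\alpha_i(a)}$ with a fixed sign. With \eqref{err}, this gives
$$
\mu_i(I(z))\ge|m_i(z_2)-m_i(z_1)|-3C_1e^{\alpha_i(a(z_1))}\ge(L/2-3C_1)e^{\alpha_i(a(z_1))}\gtrsim e^{\alpha_i(a(z))}.
$$

Thus $a-a_\mu$ is uniformly bounded. Since $a$ is Lipschitz, the $\mu_i$ are uniformly doubling. Together with Step 2, this also bounds $d_Y(f,F_\mu)$.
\end{proof}

\begin{proposition}\label{flat}
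Under the same assumptions, $\delta_\mu\prec\beta$.
\end{proposition}

\begin{proof}
By Proposition \ref{apriori}, the constants in \eqref{model} and \eqref{contraction} are now under control.

We first find $R$ and $\varepsilon_1>0$ such that $\chi(z)<1$ whenever $\beta\le\varepsilon_1$ on $D(z,R)$. Let $z'=(x,e^Ry)$. Choose a flag $\zeta$ for which both $g(z')^{-1}\zeta$ and $b(z')\hat g(z')^{-1}\zeta$ are uniformly transverse to $o^-$. By \eqref{model},
\begin{equation}\label{transport}
\hat g(z)^{-1}\hat g(z')=b(z)^{-1}\exp(a(z')-a(z))\,b(z').
\end{equation}
So $\hat g(z)^{-1}\zeta$ is close to $o$ when $R$ is large, by \eqref{contraction}. If $\varepsilon_1$ is small, then $g(z)^{-1}g(z')$ is close to $\exp(R\rho)$, so $g(z)^{-1}\zeta$ is close to $o$ as well. These two flags differ by $k(z)$, which proves the assertion.

Where $\chi<1$, the equation for the flag $g^{-1}o$ reads $y\partial_y\ell=-[\rho,\ell]+O(\beta)$. Hence, almost everywhere on each vertical line,
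$$
y\partial_y\chi\ge\chi-C\sup_{D(z,R)}\beta.
$$
Fix $0<s<1$, and let $\beta_s$ be as in \eqref{supconv}. Integrating from $y$ to $\infty$ gives $\chi\lesssim\beta_s$, and therefore $\gamma\lesssim\beta_s$.

The function $R_i=e^{-\alpha_i(a)}(m_i-n_i(x))$ is bounded by \eqref{err}, and it satisfies $y\partial_yR_i=-R_i+O(\gamma)$. Therefore
$$
|R_i(x,y)|\lesssim\int_0^y\frac ty\,\gamma(x,t)\frac{dt}t\lesssim\beta_s(x,y).
$$
If $\beta_s(z)$ is small, integration along the horizontal segment through $z$ gives, for $t\in I(z)$ and with a fixed sign,
$$
m_i(t,y)-m_i(x,y)=\pm e^{\alpha_i(a(z))}\big((t-x)/y+O(\beta_s(z))\big).
$$
So on $I(z)$, the function $n_i$ is within $C\beta_s(z)\mu_i(I(z))$ of an affine function. This gives $\delta_\mu(z)\lesssim\beta_s(z)$, an inequality which is trivial when $\beta_s(z)$ is not small. Given $p>1$, take $s>1/p$ and apply \eqref{supconv}.
\end{proof}

\begin{proposition}\label{open}
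Under the same assumptions, there is $\varepsilon>0$ with the following property. If a framing $g'$ has a form $\theta'$ with $\sup|\theta'-\theta|<\varepsilon$, then a translate of $g'K$ is at bounded distance from $F_{\mu'}$ for some tuple $\mu'$ of doubling measures.
\end{proposition}

\begin{proof}
Multiplying both framings on the right by $k$, we may assume that $g=\hat g$.

On each vertical line, consider the differential equation satisfied by $g^{-1}\zeta$ for a fixed flag $\zeta$. It has the equilibrium $o$. By \eqref{transport} and \eqref{contraction}, this equilibrium is exponentially attracting as $y$ decreases, uniformly along the line and in $x$. Apply variation of constants and the contraction principle. The perturbed equation, for $g'$, then has a solution $g'(x,\cdot)^{-1}\zeta_x$ that stays within $O(\varepsilon)$ of $o$ on the whole line and attracts a fixed neighborhood of $o$ exponentially.

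Equivalently, $g'(x,y)\zeta\to\zeta_x$ as $y\to\infty$, uniformly for $\zeta$ in that neighborhood. Since $g'(x,y)^{-1}g'(x',y)\to1$ as $y\to\infty$, the flag $\zeta_x$ does not depend on $x$. After a translation we have $\zeta_x=o$. The triangular framing of $g'K$ is then $\hat g'=m'\exp a'=g'k'$, with $k'$ within $O(\varepsilon)$ of $Z$. Since $\U$ is connected, a further translation by an element of $Z$ makes $k'=1+O(\varepsilon)$. Comparing $\fp$-parts, we get $\hat\theta'=\hat\theta+O(\varepsilon)$.

Consequently $a'$ satisfies \eqref{contraction} with $c/2$ in place of $c$. By \eqref{ray}, the limit $n'(x)=\lim_{y\to0}m'(x,y)$ exists, and $\hat g'(z)^{-1}n'(x)\exp a'(z)$ is bounded. As $\varepsilon\to0$, this expression converges uniformly in $z$ to the corresponding one for $\hat g$. So does
$$
e^{-\alpha_i(a'(z))}\big(n_i'(x+y)-n_i'(x)\big).
$$
For $\hat g$, the last quantity lies between two positive constants, so for small $\varepsilon$ the same holds for $\hat g'$. Thus $n_i'$ is continuous and increasing, the measure $\mu_i'=dn_i'$ is doubling, and $a'-a_{\mu'}$ is bounded.

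It remains to identify $n'$. For $J=[x,x+y]$, the increment $n'(x)^{-1}n'(x+y)$ is the conjugate of a bounded element of $N$ by $\exp a'(z)$. For short intervals in a compact set, it therefore equals
$$
1+\sum_i\mu_i'(J)e_i+O\Big(\sum_i\mu_i'(J)^2\Big).
$$
The same is true of the increments of $n_{\mu'}$. Multiplying over finer and finer partitions gives $n'=n'(0)n_{\mu'}$. Hence $n'(0)^{-1}g'K$ is at bounded distance from $F_{\mu'}$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{main} and \ref{pointwise}]
Let $q\in\mathcal Q$. Let $T$ be the set of $t\in[0,1]$ for which a translate of $f_{tq}$ is at bounded distance from $F_\mu$, for some tuple $\mu$ of doubling measures. Then $0\in T$. By Proposition \ref{solve} and \eqref{fq}, the forms of the framings of $f_{tq}$ are continuous in $t$ in the supremum norm and have uniformly bounded Carleson norms. So $T$ is open by Proposition \ref{open}.

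Suppose that $t_k\in T$ and $t_k\to t$. Let $g_k$ be the framings of $f_{t_kq}$, translated so as to lie at bounded distance from $F_{\mu^{(k)}}$, where $\mu_i^{(k)}([-1,1])=1$. By Proposition \ref{apriori}, the distances and the doubling constants are bounded independently of $k$. Along a subsequence, $g_k$ converges to a framing of a translate of $f_{tq}$, and $\mu^{(k)}$ converges weakly to a tuple $\mu$ of doubling measures. The distribution functions converge locally uniformly, so $F_{\mu^{(k)}}\to F_\mu$ by \eqref{chen}. Hence $t\in T$, and $T=[0,1]$.

Let $\mu$ be the tuple obtained for $t=1$. Proposition \ref{flat} and \eqref{fq} give $\delta_\mu\prec|q|$. By Lemmas \ref{prec} and \ref{fkp}, $\mu\in\mathcal W$, and the constants $[\mu_i]$ are bounded in terms of $\|q\|_C$. The harmonic map at bounded distance from $F_\mu$ is unique, so $f^\mu$ is a translate of $f_q$, and $q=q(\mu)$. Thus $q$ is determined by $\mu$, and \eqref{qmu} gives $|q|\prec\delta_\mu$. By Proposition \ref{hitchin}, every $\mu\in\mathcal W$ arises in this way.

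Next we show that $\mu$ is determined by $q$. Suppose that $g_1F_{\mu'}$ is at bounded distance from $F_\mu$, with $g_1\in G$. For any framing $g$ of a map at bounded distance from $F_\mu$, and along a subsequence, $g(x,y)\zeta$ tends to $o$ as $y\to\infty$ and to $n_\mu(x)o^-$ as $y\to0$. This holds for all $\zeta$ in an open dense set. Applying it to both descriptions, we get $g_1o=o$ and $g_1n_{\mu'}(x)o^-=n_\mu(x)o^-$. So $g_1\in B$, and each $\mu_i$ is a constant multiple of $\mu_i'$.

Finally, Lemmas \ref{prec} and \ref{fkp} turn $|q|\prec\delta_\mu\prec|q|$ into $\|q\|_C^2\asymp\sum\log[\mu_i]$. A bound for either side gives a bound for the other, by \eqref{qmu} in one direction and by the preceding argument in the other. So the constants have the stated dependence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{wp}]
If $|q|\in L^p(dA)$, then $|q|$ is bounded, and H\"older's inequality on Carleson boxes gives $q\in\mathcal Q$. If all $u_i\in B_p(\R)$, then $(e^{u_i})\in\mathcal W$ by Lemma \ref{besov}. For a corresponding pair, Theorem \ref{pointwise} and Lemma \ref{prec} show that $|q|\in L^p(dA)$ if and only if $\delta_\mu\in L^p(dA)$. Lemma \ref{besov} completes the proof.
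\end{proof}

\begin{proof}[Proof of Corollary \ref{rankone}]
Take $G={\rm SL}_2(\R)$ and $\mu=dh$, with $h(0)=0$. Then $F_\mu(z)=h(x)+i\mu(I(z))$, which is at bounded distance from every quasiconformal extension of $h$. The invariant $p_1(\Phi)$ is a constant multiple of the Hopf differential. If $\mu\in A_\infty$, the harmonic extension is $f^\mu$, and Theorem \ref{main} gives the Carleson condition.

Conversely, suppose that the Hopf differential is in $\mathcal Q$. By Theorem \ref{main}, it is also the Hopf differential of the quasiconformal harmonic extension of a homeomorphism $h_1$ with $dh_1\in A_\infty$. By Wan's uniqueness theorem \cite{Wa}, the two extensions differ by an isometry of the target. This isometry fixes $\infty$, so $dh$ is a constant multiple of $dh_1$.
\end{proof}

\end{document}
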